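\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{sublem}[thm]{Sublemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntt}[thm]{Notation}
\newtheorem{rmq}[thm]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
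\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ab}{\mathrm{Ab}}
\newcommand{\Nm}{\mathrm{N}_{F/\Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fN}{\mathfrak{N}}

\begin{document}

\title{Points of bounded degree on special subvarieties and on Atkin--Lehner quotients of Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Coleman's conjecture on endomorphism rings is equivalent to the following statement: in a Shimura variety of abelian type, only finitely many special subvarieties have a Hodge generic point of degree at most $d$. We also prove that it implies the analogue of Elkies' conjecture for Shimura curves over totally real fields of given degree, divided by any group of Atkin--Lehner involutions of square norm. Over a field other than $\Q$, these groups are arbitrarily large already at squarefree level. All these finiteness statements follow from the Bombieri--Lang conjecture, proofs of which have recently been announced.
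\end{abstract}

\section{Introduction}

Let $X^D$ be the Shimura curve of discriminant $D$ over $\Q$. The rational points of its Atkin--Lehner quotients $X^D/w_m$ have been studied by Clark \cite{Clark}, by Rotger \cite{Rotger}, by Rotger, Skorobogatov and Yafaev \cite{RSY}, and by Bruin, Flynn, Gonz\'alez and Rotger \cite{BFGR}. Building on a criterion of Parent and Yafaev \cite{PY}, Gillibert \cite{Gillibert} showed that all rational points of $X^{pq}/w_q$ are special in the non-ramified case of Ogg, when $q>245$ and $p$ is large in terms of $q$. Behind this work lies \emph{Coleman's conjecture}, which we take in its general form: for all $g$ and $d$, only finitely many rings occur as $\End(A_{\overline\Q})$, where $A$ is an abelian variety of dimension $g$ over a number field of degree at most $d$. R\'emond \cite{Remond} deduced from it uniform bounds for torsion and isogenies. Orr, Skorobogatov and Zarhin \cite{OSZ} deduced bounds for N\'eron--Severi lattices and Brauer groups.

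The underlying expectation is that a complicated Shimura variety has no generic point of small degree. On its face, Coleman's conjecture misses two parts of this expectation. First, a Shimura variety need not be defined by endomorphisms: the general member of one of Mumford's families of abelian fourfolds \cite{Mumford} has endomorphism ring $\Z$. Second, one may divide a Shimura curve by a large group $W$ of Atkin--Lehner involutions. A rational point of the quotient then lifts to a point whose degree may be as large as $\#W$. For modular curves this second problem is Elkies' conjecture on $\Q$-curves (see \cite{Elkies} and \cite{AHS}).

In this article we show that Coleman's conjecture settles the first problem for all Shimura varieties of abelian type, and the second for many groups $W$ of unbounded order. We work under either that conjecture or the \emph{Bombieri--Lang conjecture}: if $Y$ is a variety of general type and positive dimension over a finitely generated field $k$ of characteristic zero, then $Y(k)$ is not Zariski dense. Turcas \cite{Turcas} has deduced Serre's uniformity for elliptic curves from the latter. Proofs of Bombieri--Lang have been announced by Alp\"oge with a collaborator, over number fields, and by OpenAI (see \cite[\S 1.4]{Turcas} and \cite{Announce}). We have not checked these proofs, so we keep the statement as a hypothesis.

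We write $\MT(A)$ for the Mumford--Tate group of $A$. A point of a special subvariety $Z$ is \emph{Hodge generic} in $Z$ if it lies on no smaller special subvariety.

\begin{thm}
\label{main}
Assume Coleman's conjecture or the Bombieri--Lang conjecture, and let $g,d\ge 1$.
\begin{itemize}
\item[(1)] As $A$ runs over the abelian varieties of dimension $g$ over subfields of $\C$ of degree at most $d$ over $\Q$, the pairs $(H_1(A(\C),\Z),\MT(A))$ fall into finitely many isomorphism classes.
\item[(2)] In a Shimura variety of abelian type, only finitely many special subvarieties have a Hodge generic point of degree at most $d$.
\end{itemize}
Conversely, each of (1) and (2), taken in full generality, implies Coleman's conjecture.
\end{thm}

For instance, only finitely many Shimura curves in $\mathcal A_g$, those of Mumford included, have a non-special point of degree at most $d$. The part of the theorem that concerns CM points is known unconditionally, by Tsimerman \cite{Tsimerman} and Orr and Skorobogatov \cite{OS}.

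Now let $F$ be a totally real field, and let $B$ be a quaternion algebra over $F$ of discriminant $\fD$, split at exactly one real place. Let $X_0^{\fD}(\fN)$ be the Shimura curve over $F$ of Eichler level $\fN$ (see \S\ref{curves}). For a group $W$ of Atkin--Lehner involutions $w_\fm$, we denote by $s(W)$ the dimension over $\F_2$ of the image of
$$W\longrightarrow \Q^\times/\Q^{\times 2},\qquad w_\fm\longmapsto \Nm(\fm).$$

\begin{thm}
\label{mainAL}
Assume Coleman's conjecture or the Bombieri--Lang conjecture, and fix integers $n,d,s$. There are only finitely many triples $(F,B,\fN)$ with $[F:\Q]=n$ such that $X_0^{\fD}(\fN)/W$ has a non-special point of degree at most $d$ for some $W$ with $s(W)\le s$.
\end{thm}

The order of $W$ is not bounded in this statement. If every prime dividing $\fD\fN$ has even residue degree, then $s(W)=0$ for the \emph{full} Atkin--Lehner group, and we obtain the exact analogue of Elkies' conjecture. This happens, for example, when $F=\Q(\sqrt5)$, $\fD=(2)$ and $\fN$ is a product of odd primes congruent to $\pm2$ modulo $5$. For $F=\Q$ the theorem covers all the curves $X^D/w_m$, including $m=D$. It does not reach the full quotients over $\Q$ whose squarefree level has an unbounded number of prime factors. Thus Elkies' conjecture itself is not proved here.

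Here is an outline of the proof. In the second section we show that either hypothesis bounds the discriminant of $\End(A)$. For Bombieri--Lang we follow the strategy of Turcas, which is to count principally polarized varieties on one Siegel variety with level structure. In place of his class number and gluing arguments, we show that a bounded count forces an $S$-arithmetic unitary group to have small generators, in the spirit of \cite{CS}.

In the third section we pass from endomorphisms to Mumford--Tate groups. The order spanned by the $p$-adic integral points of $\MT(A)$ is, at $p$, the endomorphism ring of an auxiliary abelian variety, so its discriminant is bounded. Auxiliary varieties of this kind go back to Zarhin \cite{Zarhin}; see also \cite{Remond} and \cite{OSZ}. We then bound the discriminant of the Lie algebra of $\MT(A)$. At large primes we exponentiate nilpotent elements, as Serre, Nori and Wintenberger \cite{Wintenberger} do in the study of Galois images.

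In the fourth section we prove the two theorems. For Theorem \ref{mainAL} we use Mumford's corestriction of $B$ to $\Q$. When $\Nm(\fm)$ is a square, $w_\fm$ acts on it as a rational number times an automorphism of a lattice. Hence the quotient curve itself maps to a moduli space of abelian varieties whose dimension depends only on $n$.

\section{Endomorphism rings}

\subsection{Discriminants}

\begin{ntt}
\label{notation}
Number fields are subfields of $\C$. We write $\Ab(g,d)$ for the class of complex abelian varieties of dimension at most $g$ that have a model over a number field of degree at most $d$. For such a variety $A$ and a prime $p$, put
$$\Lambda=H_1(A(\C),\Z),\qquad V=\Lambda\otimes\Q,\qquad G=\MT(A)\subseteq\GL(V),$$
$$\Lambda_p=\Lambda\otimes\Z_p,\qquad K_p=G(\Q_p)\cap\GL(\Lambda_p).$$
The group $G$ is connected and reductive, and the geometric endomorphism ring $\End(A)$ is its commutant in $\End(\Lambda)$. We denote by $\disc(A)$ the absolute value of the determinant of the form $\Tr_V(xy)$ on $\End(A)$. It is a positive integer.
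\end{ntt}

Our hypotheses will be used only through the following statement.
\begin{itemize}
\item[(D)] \emph{For all $g$ and $d$, the function $\disc$ is bounded on $\Ab(g,d)$.}
\end{itemize}

\begin{lem}
\label{reduction}
Coleman's conjecture implies {\rm (D)}. Moreover, {\rm (D)} holds as soon as it holds for the varieties that have a principally polarized model over a field of degree at most $d$.
\end{lem}

\begin{proof}
A semisimple $\Q$-algebra has finitely many modules of dimension at most $2g$. So a given ring $\End(A)$ carries only finitely many of the forms $\Tr_V(xy)$, which proves the first assertion.

If $A$ is defined over $k$, then $A'=(A\times A^\vee)^4$ has a principal polarization over $k$ \cite{Zarhin}. Let $e\in\End(A')$ be the projector onto the first factor. Then $\End(A)=e\End(A')e$ is an orthogonal direct summand of $\End(A')$ for the trace form. Hence $\disc(A)$ divides $\disc(A')$.
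\end{proof}

\begin{lem}
\label{galois}
Let $A$ be defined over a number field $k$, and let $k'=k(A[3])$. For every prime $p$, the group $\Gal(\overline\Q/k')$ acts on the Tate module $\Lambda_p$ through $K_p$. In particular, all endomorphisms of $A$ are defined over $k'$.
\end{lem}

\begin{proof}
The identity component of the Zariski closure of the Galois image lies in $G_{\Q_p}$ \cite{DeligneHodge}, and the group of components does not depend on $p$ \cite{SerreRibet}. For $p=3$, the eigenvalues of an element of the image lie in the torsion-free group $1+3\overline\Z_3$. The algebraic group generated by this element is therefore connected. So the Zariski closure of the whole image is connected.
\end{proof}

\begin{dfn}
Let $E$ be a $\Z_p$-order in a semisimple $\Q_p$-algebra, and let $\tau(x)$ be the trace of right multiplication by $x$. We denote by $\disc(E)$ the index of $E$ in its dual for the form $\tau(xy)$. It is a power of $p$.
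\end{dfn}

If $E\subseteq E'$ are orders, then $\disc(E)=[E':E]^2\disc(E')$. If $\disc(E)=1$, then $E/pE$ is semisimple, because its radical lies in the kernel of the trace form.

\begin{lem}
\label{rightorder}
Suppose that $V$ is identified with a semisimple $\Q$-algebra $C$, in such a way that $\End(A)\otimes\Q$ is the algebra of right multiplications. Suppose also that $\Lambda_p=xE$, where $E$ is an order of $C\otimes\Q_p$ and $x\in (C\otimes\Q_p)^\times$. Then $\disc(E)$ divides $\disc(A)$.
\end{lem}

\begin{proof}
We have $\End(A)\otimes\Z_p=\{y: xEy\subseteq xE\}=E$, acting on the right.
\end{proof}

\subsection{Counting principally polarized varieties}

\begin{prop}
\label{uniform}
Assume the Bombieri--Lang conjecture. Let $g,d\ge1$, and let $\ell>12g$ be a prime. There is an integer $N$ with the following property. For every number field $L$ of degree at most $d$, the principally polarized abelian varieties of dimension $g$ over $L$ whose $\ell$-torsion points are all rational fall into at most $N$ isomorphism classes over $\C$.
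\end{prop}

\begin{proof}
These varieties give $L$-points of the fine moduli space $\mathcal A_g(\ell)$ over $\Q(\zeta_\ell)$. Every subvariety of $\mathcal A_g(\ell)$ of positive dimension is of general type \cite[Theorem 1.4]{Brunebarbe}. Under Bombieri--Lang, the number of $L$-points of a variety with this property is bounded in terms of $[L:\Q]$. This is \cite[Theorem 1.7]{AV}, whose other hypothesis, on fibered powers, is proved in \cite{Abramovich}. For $g=2$ and $\ell=29$ this argument is \cite[Lemma 2.2]{Turcas}.
\end{proof}

The next proposition is unconditional.

\begin{prop}
\label{generators}
Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $L$. Suppose that $R=\End(A)$ is defined over $L$, and let $r$ be its rank. Consider the principally polarized varieties over $L$ that admit an $L$-isogeny to $A^4$ of degree a power of $5$. If they fall into at most $N$ isomorphism classes over $\C$, then
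$$\disc(A)\le \big(2g\cdot 5^{64Nr}\big)^r.$$
\end{prop}

\begin{proof}
Let $*$ denote the Rosati involution of $R$, and also that of $\End(A^4)=M_4(R)$, which is the conjugate transpose. Put $M=M_4(R\otimes\Q)$, and let $U$ be the algebraic group defined in $M$ by $xx^*=1$. Put
$$\Gamma=U(\Q)\cap M_4(R[1/5]),\qquad \cK=U(\Q_5)\cap M_4(R\otimes\Z_5).$$
The group $\cK$ is the stabilizer of $\Lambda_5^4$ in $U(\Q_5)$. As $-1$ is a square in $\Z_5$, the sum of four squares has a hyperbolic basis $e_1,e_2,f_1,f_2$ over $\Z_5$. Let $t\in U(\Q_5)$ have matrix $\diag(5,1,5^{-1},1)$ in this basis. Let $H$ be the group generated by $\cK$ and $t$, and put $\Gamma_0=\Gamma\cap H$.

\emph{Step 1: the set $\Gamma_0\backslash H/\cK$ has at most $N$ elements.} For $h\in H$, let $\Lambda_h\subset V^4$ be the lattice equal to $h\Lambda_5^4$ at $5$ and to $\Lambda^4$ at the other primes. It is self-dual for the Riemann form, since $h$ is unitary. It is stable under $\Gal(\overline\Q/L)$, since $h$ commutes with this group. So it defines a principally polarized variety $A_h$ over $L$ of the kind counted in the statement. An isomorphism of polarized varieties $A_h\to A_{h'}$ is an element $\gamma\in U(\Q)$ with $\gamma\Lambda_h=\Lambda_{h'}$. Then $\gamma\in\Gamma$ and $\gamma h\cK=h'\cK$, so $\gamma\in\Gamma_0$.

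\emph{Step 2: the group $\Gamma_0$ has small generators.} Make $H/\cK$ into a graph by joining $h\cK$ to $hkt^{\pm1}\cK$ for all $k\in\cK$. This graph is connected, and $H$ acts on it. Let $o$ be the vertex $\cK$. By Step 1, every vertex is within distance $N-1$ of $\Gamma_0o$.

Given $\gamma\in\Gamma_0$, take a path $o=v_0,\dots,v_j=\gamma o$. Choose $\gamma_i\in\Gamma_0$ with $\gamma_io$ within distance $N-1$ of $v_i$, and with $\gamma_0=1$, $\gamma_j=\gamma$. Each $\gamma_i^{-1}\gamma_{i+1}$ moves $o$ by less than $2N$. Since $5t^{\pm1}$ is integral, it lies in $5^{-2N}M_4(R)$. Hence every element of $\Gamma_0$ is a product of elements of $\Gamma_0\cap 5^{-2N}M_4(R)$.

Let $M_0\subseteq M$ be the $\Q$-algebra spanned by $\Gamma_0$, and let $b\le16r$ be its dimension. The spans of the products of at most $j$ generators increase strictly with $j$ until they fill $M_0$. So $M_0$ is spanned by elements of $\Gamma_0\cap 5^{-32Nr}M_4(R)$.

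\emph{Step 3: the entries of the elements of $M_0$ span $R\otimes\Q$.} We argue as in Borel's density theorem. Let $H$ act on $\bigwedge^b(M\otimes\Q_5)$ by left multiplication, and let $v$ generate the line $\bigwedge^bM_0$. The group $\Gamma_0$ preserves $M_0$ and the positive definite form $\Tr(x^*y)$, so $\Gamma_0v\subseteq\{\pm v\}$. By Step 1, $H$ is a finite union of sets $\cK h\Gamma_0$. Hence $Hv$ is bounded.

The element $t$ acts diagonalizably, with powers of $5$ as eigenvalues. It therefore fixes every vector whose orbit under $t^\Z$ is bounded, and in particular every vector $h^{-1}v$. So left multiplication by $hth^{-1}$ preserves $M_0\otimes\Q_5$. As this algebra contains $1$, it contains $hth^{-1}$.

Write $\varepsilon_{ij}\in M_4(\Z_5)$ for the matrix units of the hyperbolic basis. Since $\varepsilon_{11}$ is a polynomial in $t$, the algebra $M_0\otimes\Q_5$ contains $h\varepsilon_{11}h^{-1}$ for all $h\in H$. For $x\in R\otimes\Z_5$, let $u=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. The element $h$ with block matrix $\diag(u,(u^*)^{-1})$ in the hyperbolic basis lies in $\cK$, and
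$$\varepsilon_{11}-h\varepsilon_{11}h^{-1}=x\varepsilon_{12}.$$
As $\varepsilon_{12}$ is a nonzero matrix with entries in $\Z_5$, Step 3 follows.

We can now conclude. By Steps 2 and 3, the ring $R$ contains $r$ linearly independent elements $y$, each of which is an entry of $5^{32Nr}\gamma$ for some $\gamma\in\Gamma_0$. From $\gamma\gamma^*=1$ we get $\Tr_V(yy^*)\le 2g\cdot5^{64Nr}$. The form $\Tr_V(xy^*)$ on $R$ is positive definite. Its determinant is $\disc(A)$, because $*$ is an automorphism of the lattice $R$. Hadamard's inequality gives the result.
\end{proof}

\begin{cor}
\label{BLD}
The Bombieri--Lang conjecture implies {\rm (D)}.
\end{cor}

\begin{proof}
By Lemma \ref{reduction} we may take $A$ principally polarized, of dimension $g$, over a field $k$ of degree at most $d$. Fix a prime $\ell>48g$ and put $L=k(A[3\ell])$. The degree of $L$ is bounded in terms of $g$ and $d$, and $\End(A)$ is defined over $L$ by Lemma \ref{galois}. The varieties counted in Proposition \ref{generators} have dimension $4g$. Their $\ell$-torsion is rational, because $\ell\ne5$. So Proposition \ref{uniform} bounds $N$ in terms of $g$ and $d$.
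\end{proof}

\section{Mumford--Tate groups}

In this section $A\in\Ab(g,d)$ has dimension $g$. We put $m=2g$, and we keep Notation \ref{notation}. A basis of $\Lambda$ identifies $\GL(V)$ with $\GL_m$.

\begin{ntt}
Let $\fg=\Lie G$, and let $\beta(X,Y)=\Tr_V(XY)$ on $\End(V)$. A compact real form of $G_\C$ can be conjugated into the unitary group. After this conjugation $\fg_\C$ is stable under conjugate transposition, so $\beta$ is non-degenerate on $\fg$. We denote by $\pi$ the $\beta$-orthogonal projector of $\End(V)$ onto $\fg$; it determines $G$. We denote by $\delta(A)$ the absolute value of the determinant of $\beta$ on $\fg\cap\End(\Lambda)$.

Let $C\subseteq\End(V)$ be the $\Q$-algebra spanned by $G(\Q)$. It is semisimple. Let $E_p$ be the $\Z_p$-module spanned by $K_p$. Since $K_p$ is compact and Zariski dense in $G$, this is an order of $C\otimes\Q_p$.
\end{ntt}

Most of this section is devoted to the following lemma.

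\begin{lem}
\label{delta}
If {\rm (D)} holds, then $\delta(A)$ is bounded in terms of $g$ and $d$.
\end{lem}

We begin with a known fact, whose proof we recall.

\begin{sublem}
\label{tori}
Let $T$ be a maximal torus of $G$ over an algebraically closed field of characteristic zero, written in diagonal form. Its cocharacter lattice $Y\subseteq\Z^m$ is saturated, and $Y\otimes\Q$ is spanned by vectors with coordinates $0$ and $1$. The groups $G_\C$ fall into finitely many conjugacy classes in $\GL_m(\C)$.
\end{sublem}

\begin{proof}
We may work over $\C$. The lattice $Y$ is saturated because $T$ is a subtorus of the diagonal torus. The group $G_\C$ is generated by the $\Aut(\C)$-conjugates of the Hodge cocharacter, which have weights $0$ and $1$. Move these cocharacters into $T$ by conjugation, and let $Y_1\subseteq Y\otimes\Q$ be the span of their orbits under the Weyl group. Being stable under that group, $Y_1$ is the sum of a central subspace and the coroot spaces of some simple factors. These determine a connected normal subgroup which contains all our cocharacters. That subgroup is $G_\C$, so $Y_1=Y\otimes\Q$.

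There are thus finitely many possibilities for $T$, and for the roots, which are differences of coordinates. The roots determine the coroots, since the standard scalar product on $Y$ is invariant under the Weyl group. The root datum and the weights of $V$ then determine $G_\C$ up to conjugacy.
\end{proof}

\begin{sublem}
\label{orders}
If {\rm (D)} holds, there is a constant $c=c(g,d)$ such that $\disc(E_p)\le c$ for all $p$.
\end{sublem}

\begin{proof}
Let $G$ act on $\End(V)$ by left multiplication. This identifies $\End(\Lambda)$ with $\Lambda^m=H_1(A^m,\Z)$, and makes $C$ a Hodge substructure of $V^m$. Let $\Lambda'\subset C$ be the lattice equal to $E_p$ at $p$ and to $C\cap\End(\Lambda)$ at the other primes. It is the homology of an abelian variety $A'$ of dimension at most $2g^2$, isogenous to an abelian subvariety of $A^m$.

Each completion $\Lambda'_\ell$ is stable under $K_\ell$. By Lemma \ref{galois}, the subvariety, the isogeny and $A'$ are defined over a field of degree at most $d\cdot\#\GL_m(\F_3)$. The endomorphisms of the Hodge structure $C$ are the linear maps that commute with left multiplication by $G$, that is, the right multiplications. By Lemma \ref{rightorder}, $\disc(E_p)$ divides $\disc(A')$, which is bounded by (D).
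\end{proof}

\begin{sublem}
\label{large}
There is a constant $p_0=p_0(g)$ such that, if $p>p_0$ and $\disc(E_p)=1$, then $p$ does not divide $\delta(A)$.
\end{sublem}

\begin{proof}
For a partition $P$ of $\{1,\dots,m\}$, let $\Z^P\subseteq\Z^m$ be the lattice of vectors that are constant on each block. There are finitely many pairs $(Y,P)$ with $Y$ as in Sublemma \ref{tori}. Choose $p_0\ge2m+1$ such that, for each of these pairs and each $p>p_0$:
\begin{itemize}
\item[(a)] the group $\Z^m/(Y+\Z^P)$ has no $p$-torsion;
\item[(b)] the standard scalar product on $Y\cap\Z^P$ has determinant prime to $p$.
\end{itemize}
Put $\fg_p=(\fg\otimes\Q_p)\cap\End(\Lambda_p)$. Then $\fg_p/p\fg_p$ is a Lie subalgebra of $\End(\Lambda/p\Lambda)$. Let $\fr$ be the kernel of $\beta$ on it. This is an ideal, stable under conjugation by $K_p$. We must show that $\fr=0$.

We first show that the elements of $\fr$ are nilpotent. Let $X\in\fg_p$ have reduction $\overline X\in\fr$. Choose a finite extension of $\Q_p$, with ring of integers $O$ and residue field $\kappa$, over which the semisimple part $X_s$ lies in the Lie algebra of a split maximal torus $T$ of $G$. Diagonalize $T$ over this field. Then $X_s=\diag(\lambda)$, and $\lambda\in Y\otimes O$ because the eigenvalues of $X$ are integral. Let $P$ be the partition of the indices according to the residue $\overline\lambda_i\in\kappa$, and put $Y'=Y\cap\Z^P$. By (a),
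$$\overline\lambda\in (Y\otimes\kappa)\cap(\Z^P\otimes\kappa)=Y'\otimes\kappa.$$
The blocks of $P$ give a factorization of the characteristic polynomial of $X$ into factors that are pairwise coprime over $\kappa$. The corresponding projectors therefore lie in $O[X]$. For $y\in Y'$, the element $\diag(y)$ of $\Lie T$ is an integral combination of these projectors, so it lies in $\fg_p\otimes O$. Since $\overline X\in\fr$, the number
$$\beta(X,\diag(y))=\sum_i\lambda_iy_i$$
reduces to $0$ in $\kappa$. By (b) we get $\overline\lambda=0$, so $\overline X$ is nilpotent.

In particular $X^m\in p\End(\Lambda_p)$. For $j\ge m$ we have
$$v_p(j!)<\frac{j}{p-1}<\frac{j}{2m}\le\Big\lfloor\frac jm\Big\rfloor.$$
Hence $\exp(zX)$ converges in $\GL(\Lambda_p)$ for $z\in\Z_p$, and $\exp(X)$ reduces to the finite sum $\exp(\overline X)$. The equations of $G$, evaluated at $\exp(zX)$, are power series in $z$ that vanish near $0$. They vanish identically, so $\exp(X)\in K_p$. As $\overline X$ is a polynomial in $\exp(\overline X)$, every $K_p$-stable subspace of $\Lambda/p\Lambda$ is stable under $\fr$.

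The subspace of $\Lambda/p\Lambda$ killed by $\fr$ is stable under $K_p$. Since $E_p/pE_p$ is semisimple, it has a $K_p$-stable complement. On this complement $\fr$ acts by nilpotent operators with no common kernel. By Engel's theorem the complement is zero. So $\fr$ kills $\Lambda/p\Lambda$, and $\fr=0$.
\end{proof}

\begin{sublem}
\label{small}
Fix a prime $p$ and a constant $c$. If $\disc(E_p)\le c$, then $v_p(\delta(A))$ is bounded in terms of $g$, $p$ and $c$.
\end{sublem}

\begin{proof}
It suffices to show that the pairs $(\Lambda_p,G_{\Q_p})$ fall into finitely many isomorphism classes. By Sublemma \ref{tori}, the projector $\pi$ lies on one of finitely many orbits of $\GL_m$. The $\Q_p$-points of each of these form finitely many orbits under $\GL_m(\Q_p)$ \cite[III, \S4.4]{SerreCG}. So we may fix the group $G_{\Q_p}$, and let only the lattice $\Lambda_p$ vary.

Every compact subgroup of $G(\Q_p)$ lies in a maximal one, and there are finitely many of these up to conjugacy \cite[\S3.2]{Tits}. After translating $\Lambda_p$ by $G(\Q_p)$, we may assume that $K_p$ lies in a fixed compact group. Then $E_p$ lies in a fixed maximal order $E$ of $C\otimes\Q_p$. Since $[E:E_p]^2\le c$, we have $p^aE\subseteq E_p$ for a bounded integer $a$. It follows that
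$$p^aE\Lambda_p\subseteq\Lambda_p\subseteq E\Lambda_p.$$
Any two $E$-stable lattices in $V\otimes\Q_p$ are isomorphic as $E$-modules \cite[Theorem 18.10]{Reiner}, and such an isomorphism commutes with $G$. So we may also fix $E\Lambda_p$. This leaves finitely many choices for $\Lambda_p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{delta}]
Take $c$ as in Sublemma \ref{orders}. If $p>\max(c,p_0)$, then $\disc(E_p)=1$, and $p$ does not divide $\delta(A)$ by Sublemma \ref{large}. Sublemma \ref{small} bounds the exponent of each remaining prime.
\end{proof}

\begin{prop}
\label{finite}
If {\rm (D)} holds, then the pairs $(\Lambda,G)$ fall into finitely many isomorphism classes.
\end{prop}

\begin{proof}
Let $\GL_m$ act by conjugation on $\End(\End(V))$. We claim that the orbit of $\pi$ is closed. We may suppose $\fg_\C$ stable under conjugate transposition. Then $\pi$ is an orthogonal projector for the standard hermitian form on $M_m(\C)$. So it has the least Hilbert--Schmidt norm among all projectors of its rank, and in particular in its orbit. The claim follows from the theorem of Kempf and Ness \cite{KN}.

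The projector $\pi$ maps $\End(\Lambda)$ into the dual of $\fg\cap\End(\Lambda)$, so $\delta(A)\pi$ is integral. By Lemma \ref{delta} and Sublemma \ref{tori}, $\pi$ lies in a fixed lattice and on one of finitely many closed orbits. By a theorem of Borel and Harish-Chandra \cite[Theorem 6.9]{BHC}, a closed orbit meets a $\GL_m(\Z)$-stable lattice in finitely many orbits of $\GL_m(\Z)$.
\end{proof}

\section{Points of bounded degree on Shimura varieties}

We recall one standard fact. Let $\psi$ be a non-degenerate alternating form on a lattice $\Lambda$ of rank $2g$. Let $\mathcal A_\Lambda$ be the Siegel variety over $\Q$ whose level is the stabilizer of $\Lambda\otimes\widehat\Z$. Adding a level $3$ structure gives a fine moduli space, which covers $\mathcal A_\Lambda$ with degree at most $\#\GL_{2g}(\F_3)$. So a point of $\mathcal A_\Lambda$ of degree $d$ corresponds to a member of $\Ab(g,d\cdot\#\GL_{2g}(\F_3))$, whatever the degree of $\psi$.

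\subsection{Special subvarieties}

\begin{proof}[Proof of Theorem \ref{main}]
Either hypothesis implies (D), by Lemma \ref{reduction} and Corollary \ref{BLD}. Part (1) is then Proposition \ref{finite}.

We prove (2) first for a Siegel variety. Let $x$ be a point of degree at most $d$, corresponding to a polarized Hodge structure $(\Lambda,h,\psi)$ with Mumford--Tate group $G$. Let $X^+$ be the $G(\R)^+$-conjugacy class of $h$. The smallest special subvariety $\langle x\rangle$ through $x$ consists of the points $(\Lambda,h',\psi)$ with $h'\in X^+$. So it depends only on the isomorphism class of $(\Lambda,G,X^+,\psi)$.

By (1) we may fix $(\Lambda,G)$. The weights of $h$ are prescribed, so $h$ lies in one of finitely many conjugacy classes over $\C$. The real points of each class have finitely many connected components, so we may fix $X^+$ as well. Choose one abelian variety $A_0$ with these data. Then $\psi$ is a polarization of $A_0$ of a fixed degree. There are finitely many such polarizations modulo $\Aut(A_0)$ \cite{NN}, and $\Aut(A_0)$ preserves $\Lambda$ and commutes with $G$. This proves (2) for Siegel varieties.

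Let $f\colon S\to S'$ be a finite morphism between connected components of Shimura varieties, induced by a morphism of Shimura data. It is defined over a number field. It maps $\langle x\rangle$ onto $\langle f(x)\rangle$, and $\langle x\rangle$ is an irreducible component of $f^{-1}\langle f(x)\rangle$. So (2) passes from $S'$ to $S$. If $f$ is surjective, (2) also passes from $S$ to $S'$, because points of bounded degree lift to points of bounded degree. A component of Hodge type has such a morphism to a Siegel variety. Up to a Hecke translation, a component of abelian type and a suitable component of Hodge type have such morphisms onto the same component of an adjoint Shimura variety. This proves (2).

Conversely, (1) implies Coleman's conjecture, since $(\Lambda,G)$ determines $\End(A)$. Suppose that (2) holds for the varieties $\mathcal A_g$. All Hodge generic points of a given special subvariety have isomorphic pairs $(\Lambda,G)$. So $\disc$ is bounded on principally polarized varieties of bounded dimension and degree. Lemma \ref{reduction} gives (D), and Proposition \ref{finite} gives (1).
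\end{proof}

\begin{cor}
Under either hypothesis of Theorem \ref{main}, consider an abelian scheme over a smooth geometrically connected variety $Z$ over a number field. The points of $Z$ of degree at most $d$ at which the Mumford--Tate group is smaller than the generic one are not Zariski dense.
\end{cor}

\begin{proof}
A polarization gives a map $f$ from $Z$ to a Siegel variety. For such a point $z$, the subvariety $\langle f(z)\rangle$ does not contain $f(Z)$, and it belongs to a finite list.
\end{proof}

When $Z$ is a curve, this follows unconditionally from the work of Cadoret and Tamagawa \cite{CT}.

\subsection{Atkin--Lehner quotients}
\label{curves}

Let $F$ and $B$ be as in the introduction, with $F$ embedded in $\R$ by the split place. Let $\cO\subset B$ be an Eichler order of level $\fN$ prime to $\fD$. A hat denotes the tensor product with $\widehat\Z$. We write $X_0^\fD(\fN)$ for the canonical model over $F$ of
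$$B^\times\backslash\big((\C\setminus\R)\times\widehat B^\times\big)/\widehat F^\times\widehat\cO^\times.$$
This is the quotient of the Shimura curve of level $\widehat\cO^\times$ by the class group of $F$. For $B=M_2(\Q)$ we do not add the cusps.

Let $\fm$ be a divisor of $\fD\fN$ that is prime to $\fD\fN/\fm$. The involution $w_\fm$ is right multiplication by an element $\widehat w_\fm$ of the normalizer of $\widehat\cO$. This element has reduced norm generating $\fm$, and has component $1$ at the primes not dividing $\fm$. These involutions are defined over $F$.

We use Mumford's construction \cite{Mumford}. Let $C$ now denote the corestriction of $B$ from $F$ to $\Q$. It is a central simple $\Q$-algebra of dimension $4^n$, with $C\otimes\overline\Q=\bigotimes_\sigma (B\otimes_{F,\sigma}\overline\Q)$. There is a homomorphism of algebraic groups over $\Q$
$$\rho\colon\Res_{F/\Q}B^\times\longrightarrow C^\times,\qquad b\longmapsto\bigotimes_\sigma\sigma(b),$$
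which restricts to $\Nm$ on the centre. Its image spans $C$.

Let $V=C$, with the action by left multiplication. The points of $\C\setminus\R$ define complex structures on $V\otimes\R$, through the tensor factor at the split place. As $B$ is definite at the other real places, these are polarized by an alternating form $\psi$ for which $\rho$ takes values in $\GSp(V,\psi)$ \cite[2.3.2]{DeligneCorvallis}. At a non-special point the Mumford--Tate group contains the derived group of the image of $\rho$, so the endomorphisms of the Hodge structure are the right multiplications by $C$.

For an order $\cO'$ of $B\otimes\Q_p$, let $E(\cO')$ be the $\Z_p$-span of $\rho(\cO'^\times)$. It is an order of $C\otimes\Q_p$. We write $\cO_p=\cO\otimes\Z_p$.

\begin{prop}
\label{criterion}
Assume {\rm (D)}. There is a constant $c=c(n,d,s)$ with the following property. If $s(W)\le s$ and $X_0^\fD(\fN)/W$ has a non-special point of degree at most $d$ over $F$, then $\disc E(\cO_p)\le c$ for every prime $p$.
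\end{prop}

\begin{proof}
Fix $p$. Let $W'$ be the group of those $w_\fm\in W$ for which $\Nm(\fm)$ is a square prime to $p$. Its index is at most $2^{s+n}$. So $X_0^\fD(\fN)/W'$ has a non-special point $x$ of degree at most $2^{s+n}nd$ over $\Q$.

Let $\cK\subset\widehat B^\times$ be generated by $\widehat F^\times\widehat\cO^\times$ and the elements $\widehat w_\fm$ with $w_\fm\in W'$. For $k\in\cK$ there is a unique positive rational number $a(k)$ such that
$$\Nm(\nrd k)\in a(k)^2\,\widehat\Z^\times,$$
as one sees on the generators. Put $\rho'(k)=a(k)^{-1}\rho(k)$. The homomorphism $\rho'$ agrees with $\rho$ on $\widehat\cO^\times$, and maps $\widehat F^\times$ into $\widehat\Z^\times$. Since $\widehat F^\times\widehat\cO^\times$ has finite index in $\cK$, the group $\rho'(\cK)$ stabilizes $\Lambda\otimes\widehat\Z$ for some lattice $\Lambda\subset V$. The components at $p$ of the elements of $\rho'(\cK)$ lie in $\Z_p^\times\rho(\cO_p^\times)$. We may therefore choose $\Lambda$ with $\Lambda_p=E(\cO_p)$.

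By the functoriality of canonical models \cite[5.4]{DeligneTravaux}, $\rho$ induces a morphism over $F$ from the Shimura curve of level $\widehat\cO^\times$ to $\mathcal A_\Lambda$. This morphism is invariant under $\cK$. Indeed $\rho(k)=a(k)\rho'(k)$, where the rational scalar $a(k)$ acts trivially on $\mathcal A_\Lambda$ and $\rho'(k)$ lies in the level subgroup. We obtain a morphism over $F$
$$X_0^\fD(\fN)/W'\longrightarrow\mathcal A_\Lambda.$$

The image of $x$ is an abelian variety $A$ of dimension $2^{2n-1}$. It has a model over a field whose degree is bounded in terms of $n$, $d$ and $s$. Its homology is a lattice in $C$ whose completion at $p$ is $\rho(b)E(\cO_p)$, for some $b\in(B\otimes\Q_p)^\times$. By Lemma \ref{rightorder}, $\disc E(\cO_p)$ divides $\disc(A)$, which is bounded by (D) independently of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainAL}]
Again (D) holds. Let $c$ be the constant of Proposition \ref{criterion}, and let $(F,B,\fN)$ be a triple as in the theorem.

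We first show that a prime $p>\max(c,2)$ is unramified in $F$ and prime to $\fD\fN$. Let $\cO'\supseteq\cO_p$ be an Eichler order whose level is the radical of that of $\cO_p$, and let $J$ be its Jacobson radical. The order $E=E(\cO')$ contains $E(\cO_p)$. So $\disc(E)=1$, and $E/pE$ is semisimple. The group $1+J$ is a normal pro-$p$ subgroup of $\cO'^\times$, so it acts trivially on every simple $E/pE$-module. Hence
$$\rho(1+J)\subseteq 1+pE.$$
For $y\in J$, all eigenvalues of $\rho(1+y)$ are thus congruent to $1$ modulo $p$.

Let $\sigma\colon F\to\overline\Q_p$ be an embedding, and let $\alpha,\alpha'$ be the eigenvalues of $\sigma(y)\in M_2(\overline\Q_p)$. Then $(1+\alpha)/(1+\alpha')$ is a quotient of two eigenvalues of $\rho(1+y)$. It follows that
\begin{equation}
\label{eigen}
v_p(\alpha-\alpha')\ge1.
\end{equation}
Let $\fp$ be the prime of $F$ induced by $\sigma$, and let $\varpi$ be a uniformizer at $\fp$. If $\fp$ divides $\fD\fN$, the $\fp$-component of $J$ contains an element $y$ of trace zero with $y^2=\varpi$. Then $v_p(\alpha-\alpha')\le1/2$, which contradicts \eqref{eigen}. If $\fp$ is prime to $\fD\fN$ and ramified over $p$, the element $y=\diag(\varpi,0)$ contradicts \eqref{eigen} in the same way.

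By Hermite's theorem there are therefore finitely many $F$. There are then finitely many $B$, and finitely many primes that can divide $\fN$.

It remains to bound the exponent in $\fN$ of a fixed prime $\fp$ above $p$, for fixed $F$ and $B$. Fix a maximal order $\cO(0)$ of $B\otimes\Q_p$, and identify its $\fp$-component with a matrix ring. Let $\cO(j)$ be the suborder of elements that are upper triangular modulo $\fp^j$, and put $E_j=E(\cO(j))$. If $\fp^j$ divides $\fN$, then a conjugate of $\cO_p$ lies in $\cO(j)$, and so $\disc(E_j)\le c$.

Suppose that this happens for every $j$. Then there is an integer $a$ with $p^aE_0\subseteq E_j$ for all $j$. Let $E_\infty$ be the $\Z_p$-span of $\rho(\bigcap_j\cO(j)^\times)$. By the continuity of $\rho$, for $j$ large we have
$$E_j\subseteq E_\infty+p^{a+1}E_0\subseteq E_\infty+pE_j.$$
Nakayama's lemma gives $E_\infty=E_j$, so $E_\infty$ spans $C\otimes\Q_p$. But $\bigcap_j\cO(j)^\times$ is triangular at $\fp$, so it stabilizes a nonzero proper subspace of $\bigotimes_\sigma\overline\Q_p^{\,2}$. This contradiction bounds $j$.
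\end{proof}

\begin{rmq}
The condition on $s(W)$ serves only to make the numbers $a(k)$ rational. For $F=\Q$ and squarefree level we have $\#W=2^{s(W)}$, which is why the argument stops short of Elkies' original conjecture.
\end{rmq}

\end{document}
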